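\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\vep}{\varepsilon}
\newcommand{\KO}[1]{$(\mathrm{KO})_{#1}$}

\begin{document}
\title{\bf Symmetry of large solutions in a ball\\ for an arbitrary nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract} To every locally Lipschitz function $g$, whatever its sign, growth or oscillation, we attach a radius $R_*\in[0,\infty]$ such that $-\Delta u+g(u)=0$ has no large solution in smaller balls, and only radial ones in larger balls. Thus Brezis' symmetry conjecture holds for every $g$ and for all radii except possibly one. If $g$ is merely continuous, the same is true with local symmetry in place of radial symmetry.}

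\section{Introduction}

Let $N\ge2$ and $B_R=\{x\in\R^N:|x|<R\}$. Given a continuous function $g:\R\to\R$, we consider the problem
\begin{equation}\label{large}
-\Delta u+g(u)=0\quad\text{in }B_R,\qquad \lim_{|x|\to R}u(x)=\infty .
\end{equation}
Its solutions, called large solutions, are taken in $C^1(B_R)$ and satisfy the equation in the sense of distributions. When the boundary value is a finite constant and $u$ stays below it, the theorem of Gidas, Ni and Nirenberg \cite{GNN} shows that $u$ is radial, and it asks nothing of $g$ beyond local Lipschitz continuity. Brezis conjectured that the solutions of \eqref{large} are radial as well (see \cite{PV}).

The published results concern functions $g$ which are nonnegative near infinity and satisfy the condition of Keller \cite{Ke} and Osserman \cite{Os},
\[
\int^\infty\frac{dt}{\sqrt{G(t)}}<\infty,\qquad G(t)=\int_0^tg .
\]
After the work of McKenna, Reichel and Walter \cite{MRW}, Porretta and V\'eron \cite{PV} proved the conjecture when $g$ is convex near infinity. Costin and Dupaigne \cite{CD} only needed $g(t)+Kt$ to be nondecreasing for large $t$. Cort\'azar, Elgueta and Garc\'{\i}a-Meli\'an \cite{CEG} replaced $Kt$ by $Kt^5$, and by larger terms if $G$ grows fast enough. In all these papers a lower bound on $g'$ is used to control the moving planes where they meet the boundary.

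Here we take the conjecture in the generality of \cite{GNN}, with no assumption on $g$ at infinity. In particular $g$ may change sign infinitely often, and $G$ may be far from any monotone function. The friction term $(N-1)U'/r$ in the radial equation can then prevent blow-up, so it has to enter the Keller--Osserman condition. For $c>0$ we say that $g$ satisfies \KO{c} if there is a positive $C^1$ function $p$, defined near $+\infty$, such that
\begin{equation}\label{KO}
pp'+cp\le g,\qquad \int^\infty\frac{dt}{p(t)}<\infty .
\end{equation}
This says that $U''+cU'\le g(U)$ has an increasing solution which blows up in finite time, with $U'=p(U)$. The condition gets stronger as $c$ increases. We set
\[
c_*=\sup\{c>0:\ g\text{ satisfies \KO{c}}\},\qquad R_*=\frac{N-1}{c_*}\in[0,\infty],
\]
with $\sup\emptyset=0$. Our main result is the following.

\begin{theorem}\label{T1}
Let $g$ be any locally Lipschitz function on $\R$.
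\begin{itemize}
\item[(i)] If $R<R_*$, problem \eqref{large} has no solution.
\item[(ii)] If $R>R_*$, every solution of \eqref{large} is radial, and $\partial_ru>0$ in $B_R\setminus\{0\}$.
\item[(iii)] If $R>R_*$ and $g\le0$ at some point, problem \eqref{large} has a solution.
\end{itemize}
\end{theorem}

Hence, for a given $g$, the conjecture can fail for at most one radius, namely the smallest one for which a large solution exists. We do not know what happens at $R=R_*$ when $0<R_*<\infty$. Such values of $R_*$ do occur (Remark~\ref{example}), but only if $G$ oscillates very strongly. If $G$ is comparable near infinity to a positive nondecreasing function, then $R_*$ is $0$ or $\infty$ and no radius is left out (Corollary~\ref{cor}). This covers the nonlinearities of the papers quoted above, and also, for instance, $t_+^q(1+\beta\sin t)$ with $q>1$ and any real $\beta$.

Lipschitz continuity is needed only at the very end of the proof. Following Brock \cite{B2}, we call a solution $u$ \emph{locally symmetric} if, for every $t>\min u$, the set $\{u<t,\ \nabla u\neq0\}$ is a countable disjoint union of annuli $\{r_k<|x-z_k|<R_k\}$, $r_k\ge0$, in each of which $u$ is a function of $|x-z_k|$ with positive derivative.

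\begin{theorem}\label{T2}
Let $g$ be any continuous function on $\R$. If $R<R_*$, problem \eqref{large} has no solution. If $R>R_*$, every solution $u$ is locally symmetric, and it is radial if $g(u)\ge0$ in $B_R$.
\end{theorem}

For continuous $g$, local symmetry is the most one can expect (Remark~\ref{nonradial}).

We do not use moving planes. We first prove a symmetry criterion, Theorem~\ref{crit}, which has the role of the gradient criterion of \cite{PV} but requires only integral information on the direction of $\nabla u$. It rests on Brock's continuous Steiner symmetrization \cite{B1,B2}, a tool applied to overdetermined problems in \cite{B3} and to unbounded entire solutions in \cite{DER}. To verify the criterion we prove a sharp bound $|\nabla u|\le p(u)$, where $p$ is the slope of a radial solution blowing up on $\partial B_R$, and insert it in a Pohozaev identity. This bound is of the type introduced by Modica \cite{Mo}, and we derive it by a two-point argument in the manner of Andrews and Xiong \cite{AX}. For monotone $g$, bounds on large solutions by the one-dimensional slope $\sqrt{2G}$ were used in \cite{CDG,Ki} to prove uniqueness.

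\section{Proof of the results}

Replacing $u$ by $u(Rx)$ multiplies $g$ by $R^2$ and $c_*$ by $R$. We therefore take $R=1$ and write $B=B_1$ and $n=N-1$, so that $R>R_*$ means $c_*>n$. Unless otherwise stated $g$ is only continuous. Solutions belong to $W^{2,q}_{\rm loc}(B)$ for every $q<\infty$. We write $x=(x_1,x')$, $\hat x=x/|x|$, $v_r=\nabla v\cdot\hat x$ and $\nabla_\tau v=\nabla v-v_r\hat x$.

Let $w\ge0$ be a Lipschitz function with compact support in $B$, and let $E(w)=\int|\nabla w|^2$. Its continuous Steiner symmetrization in the variable $x_1$ is a family $(w^s)_{s\ge0}$ of nonnegative Lipschitz functions supported in $\overline B$, with the following properties \cite{B1,B2}.
\begin{itemize}
\item[(S1)] $w^s$ is equimeasurable with $w$, and $(\phi(w))^s=\phi(w^s)$ if $\phi$ is Lipschitz and nondecreasing with $\phi(0)=0$.
\item[(S2)] $\|w^s-w\|_\infty\le s\|\nabla w\|_\infty$ and $E(w^s)\le E(w)$.
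\item[(S3)] If $w(\cdot,x')\ge k$ on $[m-\ell,m+\ell]$, then $w^s(\cdot,x')\ge k$ on $[me^{-s}-\ell,me^{-s}+\ell]$.
\item[(S4)] Suppose that $w$ is $C^1$ in $\{w>0\}$ and that, for every choice of the direction $x_1$, we have $E(w)-E(w^s)=o(s)$ as $s\to0$. Then $\{w>0,\ \nabla w\ne0\}$ is a countable disjoint union of open annuli, in each of which $w$ is a function of the distance to the center, with negative derivative.
\end{itemize}
Property (S3) comes from the definition: the symmetrization acts on the sections of the superlevel sets, preserves inclusions, and moves the center $m$ of an interval to $me^{-s}$. Property (S4) combines Theorems 6.1 and 6.2 of \cite{B2}.

We begin with the symmetry criterion.

\begin{theorem}\label{crit}
Let $u$ solve \eqref{large} in $B$. Let $p$ be positive and continuous on $[\min u,\infty)$, with $p^{-3}$ integrable, and assume that $|\nabla u|\le p(u)$. Set
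\[
\nu=\frac{\nabla u}{p(u)},\quad \delta=1-|\nu|^2,\quad \Gamma(t)=\int_t^\infty\frac{d\tau}{p(\tau)^3},\quad A_\vep=\{\vep<\Gamma(u)<2\vep\}.
\]
If, as $\vep\to0$,
\begin{equation}\label{cond}
\int_{A_\vep}(1-\nu\cdot\hat x)\,dx=O(\vep),\qquad \int_{A_\vep}\delta^2\,dx=o(\vep),
\end{equation}
then $u$ is locally symmetric.
\end{theorem}

\begin{proof}
Note that $\delta\ge0$ and
\begin{equation}\label{id}
\delta+|\nu-\hat x|^2=2(1-\nu\cdot\hat x).
\end{equation}

\noindent{\it Step 1: truncation.} Fix a nondecreasing $\zeta\in C^1(\R)$ which vanishes exactly on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. For small $\vep$ let
\[
\Psi(t)=\int_t^\infty\zeta(\Gamma(\tau)/\vep)\,d\tau,\qquad w=\Psi(u)\in C^1_c(B).
\]
The function $\Psi$ is $C^2$, decreases strictly until it reaches $0$, and then stays there. Hence $f(\Psi)=-\Psi'g-\Psi''p^2$ defines a continuous function $f$ on $[0,\max w]$, and
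\[
-\Delta w=f(w)+\Psi''(u)p(u)^2\delta,\qquad 0\le\Psi''(u)\le\frac{C}{\vep\,p(u)^3}\,{\bf 1}_{A_\vep}.
\]
If $F'=f$, then $\int_BF(w^s)=\int_BF(w)$ by (S1). Together with (S2) and the uniform continuity of $f$, this gives $\int f(w)(w-w^s)=o(s)$. Now $E(w)-E(w^s)\le2\int\nabla w\cdot\nabla(w-w^s)$. Integrating by parts and using Fatou's lemma, which applies by (S2), we obtain
\begin{equation}\label{flux}
D(w):=\limsup_{s\to0}\frac{E(w)-E(w^s)}s\le\frac C\vep\int_{A_\vep}\delta\,\frac{V}{p(u)}\,dx,
\end{equation}
where $V=\limsup_{s\to0}(w-w^s)_+/s$ and $C$ depends only on $\zeta$.

\smallskip
\noindent{\it Step 2: estimate of $V$.} We have $|\partial_1w|\le p(u)|\nu_1|$. Applying (S3) to the interval with center $x_1$ and radius $s|x_1|$, we find
\begin{equation}\label{V}
V\le|x_1|\,|\partial_1w|\le|x_1|\,p(u)|\nu_1| .
\end{equation}
Fix $\gamma\in(0,1/4)$, and take $\vep$ so small that in $A_\vep$ the function $u$ exceeds its maximum over $K=\{|x|^2\le1-3\gamma^2\}$. Define
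\[
H=\{x\in A_\vep:\ x_1\ge2\gamma,\ \ u(\xi,x')>u(x)\text{ for some }\xi\in[\gamma,x_1]\},
\]
and let $H'$ be the corresponding set for the direction $-x_1$.

Let $x\in A_\vep\setminus H$ with $x_1\ge2\gamma$. The points $(\xi,x')$ with $|\xi|\le x_1-\gamma$ lie in $K$, so $w(\cdot,x')\ge w(x)$ on the whole of $[\gamma-x_1,x_1]$. For $s<1$ the interval $[\gamma-x_1,x_1+\gamma s]$ has its center in $[0,\gamma]$. In (S3) it moves to the left by at most $\gamma s$, and so it still contains $x_1$. Therefore $V(x)\le\gamma|\partial_1w(x)|$. The same argument applies for $x_1\le-2\gamma$, and \eqref{V} covers $|x_1|<2\gamma$. Thus
\begin{equation}\label{V2}
V\le2\gamma\,p(u)\quad\text{in }A_\vep\setminus(H\cup H').
\end{equation}

\noindent{\it Step 3: the sets $H$ and $H'$.} Fix $x'$, and consider the open set of those $\xi>\gamma$ for which $u(\xi,x')<\max_{[\gamma,\xi]}u(\cdot,x')$. It contains the section of $H$. Since $u$ blows up on $\partial B$, each of its components ends inside $B$, and $u$ takes the same value at the two endpoints. The function ${\bf 1}_{A_\vep}\nu_1$ is the $x_1$-derivative of a Lipschitz function of $u$, so its integral over each component is zero. Moreover $|\nu-\hat x|\ge\gamma$ wherever $x_1>\gamma$ and $\nu_1<0$. By \eqref{id} and \eqref{cond},
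\[
\int_H|\nu_1|\le2\int_{A_\vep\cap\{x_1>\gamma\}}(\nu_1)_-\le\frac2{\gamma^2}\int_{A_\vep}|\nu-\hat x|^2\le\frac{C\vep}{\gamma^2},
\]
and likewise for $H'$. Inserting \eqref{V} and \eqref{V2} in \eqref{flux}, we get
\begin{equation}\label{D}
D(w)\le\frac{C\gamma}\vep\int_{A_\vep}\delta+\frac C\vep\Big(\int_{A_\vep}\delta^2\Big)^{1/2}\Big(\int_{H\cup H'}|\nu_1|\Big)^{1/2}\le C\gamma+o(1)
\end{equation}
as $\vep\to0$, with $C$ independent of $\gamma$.

\smallskip
\noindent{\it Step 4: conclusion.} Fix $t>\min u$ and let $w_t=(t-u)_+$. If $2\vep<\Gamma(t)$, then $w_t=(w-k)_+$ with $k=\Psi(t)$. We have $E(w)=E(w_t)+E(\min(w,k))$, and by (S1) the same splitting holds after symmetrization. Applying (S2) to both parts gives
\[
0\le E(w_t)-E(w_t^s)\le E(w)-E(w^s).
\]
Letting $\vep\to0$ and then $\gamma\to0$ in \eqref{D}, we find $D(w_t)=0$. The direction $x_1$ was arbitrary, so (S4) applies to $w_t$.
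\end{proof}

\begin{remark}\label{nonradial}
Let $U\in C^2([0,1))$ equal $(1-r)^{-1}$ near $r=1$, with $U'=0$ on $\{0\}\cup[\frac13,\frac23]$ and $U'>0$ elsewhere. Then $g(U)=U''+nU'/r$ defines a continuous function $g$, with $R_*=0$. Translating slightly the part of $U(|x|)$ which lies in $B_{1/3}$ produces a nonradial solution of \eqref{large}. Examples of this kind are well known for the Dirichlet problem \cite{B2}.
\end{remark}

The core of Theorems \ref{T1} and \ref{T2} is the next statement.

\begin{theorem}\label{main}
Assume that $g$ satisfies \KO{c} for some $c>n$. Then every solution of \eqref{large} in $B$ is locally symmetric.
\end{theorem}

The proof takes five lemmas. Two elementary facts will be used several times. First, if $p>0$, $\rho'=1/p$ and $v=\rho(u)$, then
\begin{equation}\label{eqv}
p(u)\,\Delta v=g(u)-(pp')(u)\,|\nabla v|^2 .
\end{equation}
Second, a locally Lipschitz function $F$ maps null sets to null sets, and therefore:
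\begin{itemize}
\item[(N)] if $F(t(\lambda))=\lambda$ for all $\lambda$ in an interval, then any given monotone function has a finite derivative at $t(\lambda)$ for almost every $\lambda$.
\end{itemize}

\begin{lemma}\label{ode}
Assume \KO{c} and let $t_0\in\R$.
\begin{itemize}
\item[(i)] For large $A$, the solution $P_A$ of $PP'+cP=g$, $P(t_0)=A$, is defined and positive on $[t_0,\infty)$, and $\int_{t_0}^\infty dt/P_A\to0$ as $A\to\infty$.
\item[(ii)] Let $k$ be continuous with $0\le k\le c'<c$, and let $p$ solve $pp'+kp=g$ on $[t_1,T)$, with $t_1\ge t_0$ and $p(t_1)\ge P_A(t_1)$. Then $p\ge P_A$, and $p$ is bounded on bounded sets. If $T=\infty$, then $p(t)\to\infty$, and $p(t)^2\ge\kappa\int_{t_1}^tp$ for some $\kappa>0$.
\end{itemize}
\end{lemma}

\begin{proof}
On a compact interval we have $|P_A'|\le c+1$ as long as $P_A>\max|g|$. Hence $P_A\to\infty$ locally uniformly. For large $A$, the solution $P_A$ thus exceeds the function in \eqref{KO} at a fixed point, and stays above it afterwards by comparison. Dominated convergence gives (i).

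In (ii), $p\ge P_A$ by comparison, and $(p^2)'\le2g$. The function $X=p^2-P_A^2\ge0$ satisfies
\[
X'=2(c-k)p-2c(p-P_A)\ge2(c-c')p-2cX/p .
\]
As $1/p$ is integrable, this yields $X\ge\kappa\int_{t_1}^tp$. The last integral tends to infinity because $(t-t_1)^2\le\int_{t_1}^tp\int_{t_1}^tp^{-1}$.
\end{proof}

To bound the gradient we connect the equation with constant friction ($\theta=0$) to the radial equation ($\theta=1$) through the systems
\begin{equation}\label{sys}
pp'+\frac nr\,p=g,\qquad r'=\frac\theta p,\qquad 0\le\theta\le1 .
\end{equation}

\begin{lemma}\label{two}
Let $u$ solve \eqref{large} in $B$. Let $(p,r)$ be a positive solution of \eqref{sys} on $[t_1,\infty)$ such that $1/p$ is integrable, $r(\infty)\ge1$, and $|\nabla u|<p(t_1)$ on $\{u=t_1\}$. Define
\[
v=-\int_{\max(u,t_1)}^\infty\frac{dt}p\in C(\overline B),\qquad \mu=\max_{x,y\in\overline B}\big(v(y)-v(x)-|x-y|\big).
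\]
If $\mu>0$ and the maximum is attained at $(x,y)$, then $x\in B$, $u(x)>t_1$, and
\[
\nabla v(x)=\frac{y-x}{|y-x|},\qquad(1-\theta)|x-y|\le\theta\mu .
\]
In particular, if $\theta=0$, then $\mu=0$, that is, $|\nabla u|\le p(u)$ in $\{u>t_1\}$.
\end{lemma}

\begin{proof}
Since $v(y)>v(x)$, we have $x\in B$ and $d=|x-y|>0$. If $u(x)\le t_1$, the Lipschitz constant of $v$ near $x$ is less than $1$, and moving $x$ towards $y$ gives a value larger than $\mu$. So $u(x)>t_1$, and the formula for $\nabla v(x)$ follows. Put $\alpha=r(u(x))$. By \eqref{eqv}, $\Delta v$ is continuous in $\{u>t_1\}$ and equals $n/r(u)$ where $|\nabla v|=1$. We claim that
\begin{equation}\label{claim}
r(u(y))\ge\alpha+d ,
\end{equation}
where $u(y)=\infty$ if $y\in\partial B$.

If $y\in\partial B$, then $d=1-|x|$ and $x$ maximizes $|\cdot|-v$. Hence $x\ne0$ and $n/|x|\le\Delta v(x)=n/\alpha$. This gives $\alpha+d\le1\le r(\infty)$.

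If $y\in B$, then also $|\nabla v(y)|=1$. With $\beta=\alpha+d$, the function
\[
\xi\mapsto v(y+\beta\xi)-v(x+\alpha\xi)-|y-x+d\,\xi|
\]
has a maximum at $\xi=0$. Its Laplacian there is $n\beta^2/r(u(y))-n\alpha-nd\le0$, which is \eqref{claim}.

Finally, $d\le r(u(y))-r(u(x))=\theta\,(v(y)-v(x))=\theta(d+\mu)$.
\end{proof}

In the next three lemmas we assume \KO{c} with $c>n$, and $u$ is a solution of \eqref{large} in $B$.

\begin{lemma}\label{grad}
Let $t_0<\min u$. There are positive $C^1$ functions $p,\rho$ on $[t_0,\infty)$ and a constant $\kappa>0$ such that
\begin{equation}\label{prof}
pp'+\frac n\rho\,p=g,\quad\rho'=\frac1p,\quad\rho(\infty)=1,\quad p(\infty)=\infty,\quad p(t)^2\ge\kappa\int_{t_0}^tp,
\end{equation}
and $|\nabla u|\le p(u)$ in $B$.
\end{lemma}

\begin{proof}
{\it Step 1: a family of profiles.} Fix $r_1\in(n/c,1)$, and then $A$ with $\int_{t_0}^\infty dt/P_A<1-r_1$. For $(\theta,r_0)\in[0,1]\times[r_1,2]$, solve \eqref{sys} with $p(t_0)=A$ and $r(t_0)=r_0$. By Lemma~\ref{ode} the solution is global and $p\ge P_A$. By dominated convergence, $1/p$ depends continuously on $(\theta,r_0)$ in $L^1(t_0,\infty)$. Define $v$ and $\mu$ as in Lemma~\ref{two}, with $t_1=t_0$. Then $r(\infty)$ and $\mu$ are continuous functions of $(\theta,r_0)$, and so is $v$ in $C^1_{\rm loc}(B)$. Let $\mathcal P$ be the set of parameters for which $\theta<1$ and $r(\infty)>1$.

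\smallskip
\noindent{\it Step 2: the set $\{\mu=0\}$ is relatively open in $\mathcal P$.} Consider a parameter in $\mathcal P$ with $\mu=0$, and let $(p,r)$ be its profile, so that $|\nabla u|\le p(u)$. Choose $t_1$ with $r(t_1)>1$, and solve
\[
\tilde p\tilde p'+n\tilde p=g,\qquad\tilde p(t_1)=p(t_1)+\eta,\qquad\eta\ge0 .
\]
Again $\tilde p\ge P_A$. For $\eta=0$ we have $\tilde p<p$ on $(t_1,\infty)$, because $n/r<n$ there. So we can fix $\eta>0$ with $\tilde p(t_1+1)<p(t_1+1)$. Lemma~\ref{two}, with $\theta=0$ and $r\equiv1$, gives $|\nabla u|\le\tilde p(u)$ in $\{u>t_1\}$.

Suppose that $\mu_j>0$ along a sequence in $\mathcal P$ converging to our parameter, and let $(x_j,y_j)$ be maximum points. For large $j$ we have $r_j(t_1)>1$ and $p_j(t_1+1)>\tilde p(t_1+1)$, whence $p_j>\tilde p$ on $[t_1+1,\infty)$. Thus $|\nabla v_j|<1$ where $u\ge t_1+1$. By Lemma~\ref{two}, the points $x_j$ stay in the compact set $\{u\le t_1+1\}$, and $|x_j-y_j|\le C\mu_j\to0$. The gradients $\nabla v_j$ are locally equicontinuous, so
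\[
\mu_j=v_j(y_j)-v_j(x_j)-\nabla v_j(x_j)\cdot(y_j-x_j)=o(|x_j-y_j|)=o(\mu_j),
\]
a contradiction.

\smallskip
\noindent{\it Step 3: continuation.} For $\theta=1$ we have $r(\infty)<1$ at $r_0=r_1$, and $r(\infty)>1$ at $r_0=2$. Let $\bar r$ be the largest value of $r_0$ for which $r(\infty)=1$. If $\bar r<r_0\le2$ and $\theta<1$ is close enough to $1$, the path $([0,\theta]\times\{2\})\cup(\{\theta\}\times[r_0,2])$ lies in $\mathcal P$. By Lemma~\ref{two}, $\mu=0$ at $(0,2)$. By Step 2 and continuity, $\mu=0$ on the whole path. Letting $\theta\to1$ and then $r_0\to\bar r$, we get $\mu=0$ at $(1,\bar r)$. The corresponding profile, with $\rho=r$, satisfies \eqref{prof} by Lemma~\ref{ode}.
\end{proof}

We now fix $p$ and $\rho$ as in Lemma~\ref{grad}, use the notation of Theorem~\ref{crit}, and set
\[
v=\rho(u),\qquad\psi=v-|x| .
\]
Then $\nabla v=\nu$, $|\nabla v|\le1$, and $v=1$ on $\partial B$. Hence $\psi\ge0$. The next lemma corresponds to the estimate on the difference of two large solutions obtained in \cite{CD,CDG} for $g\ge0$.

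\begin{lemma}\label{height}
There is a constant $C_0$ such that $\psi\le C_0\Gamma(u)$ near $\partial B$.
\end{lemma}

\begin{proof}
For $t>u(0)$ let $a(t)=\min\{|x|:u(x)\ge t\}$ and $\omega=\rho-a$. The function $a$ is nondecreasing and tends to $1$, and the minimum is attained at a point where $u=t$. Thus $\omega\ge0$, $\omega(\infty)=0$, and $\psi\le\omega(u)$ where $u>u(0)$. Moreover $\omega$ is nonincreasing. Indeed, if $t<t'$, the segment from $0$ to a point realizing $a(t')$ meets $\{u=t\}$, and $|\nabla v|\le1$ gives $\rho(t')-\rho(t)\le a(t')-a(t)$. Fix $t_1$ with $a(t_1)\ge1/2$ and put $\sigma(t)=\int_{t_1}^tp$.

\smallskip
\noindent{\it Step 1: a barrier.} The function $F(t)=p(t)^2-8n\int_{t_1}^t\omega p$ is locally Lipschitz, and $F/p^2\to1$ by \eqref{prof}. For $\lambda>F(t_1)$ let $t(\lambda)$ be the last point where $F=\lambda$. By (N) we can fix $\lambda$ so that $a$ has a finite derivative at $t_2=t(\lambda)$. For $t\ge t_2$ define
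\[
Z(t)=\lambda+8n\int_{t_1}^t\omega p,\qquad\tilde p=\sqrt{p^2-Z},\qquad\tilde\rho(t)=1-\int_t^\infty\frac{d\tau}{\tilde p},
\]
allowing $\tilde\rho(t_2)=-\infty$. Then $\tilde p(t_2)=0$, and $0<\tilde p<p$ on $(t_2,\infty)$. Since $a\rho\ge1/4$,
\begin{equation}\label{super}
g-\tilde p\tilde p'=\frac{np}\rho+4n\omega p\ge\frac{np}a\quad\text{a.e. in }(t_2,\infty).
\end{equation}

We claim that $\tilde\rho\le a$. Otherwise, with $\tilde v=\tilde\rho(u)$, the function $\tilde v-|x|$ has a positive maximum over $\{u\ge t_2\}$, at some $x_0\in B$. If $u(x_0)=t_2$, then $\tilde\rho-a$ is maximal at $t_2$. This is impossible, because $\tilde\rho$ has an infinite right derivative there. If $u(x_0)>t_2$, then $|\nabla\tilde v(x_0)|=1$. Near $x_0$ we have $\nabla u\neq0$, so \eqref{eqv} holds almost everywhere for the locally Lipschitz function $\tilde p$. With \eqref{super} and $a(u(x))\le|x|$ it gives
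\[
\Delta\tilde v\ge\frac{p(u)}{\tilde p(u)}\,\frac n{|x|}-o(1)\quad\text{as }x\to x_0 .
\]
Hence $\tilde v-|x|$ is strictly subharmonic near its maximum point, which is again impossible.

\smallskip
\noindent{\it Step 2: $Z$ is bounded.} Take $t_3>t_2$ so large that $Z\le p^2/2$ on $[t_3,\infty)$ and $\int_{t_3}^\infty dt/p\le\kappa/(16n)$. By Step 1,
\begin{equation}\label{om}
\omega(t)\le\int_t^\infty\Big(\frac1{\tilde p}-\frac1p\Big)d\tau\le\int_t^\infty\frac Z{p^3}\,d\tau\qquad(t\ge t_3).
\end{equation}
The function $Z$ is nondecreasing, and $Z/\sigma$ is nonincreasing because $\omega$ is. Hence $\sigma(\min(t,\tau))Z(\tau)\le\sigma(\tau)Z(t)$. By \eqref{om}, Fubini's theorem and \eqref{prof},
\[
Z(t)-Z(t_3)\le8n\int_{t_3}^\infty\frac{\sigma(\min(t,\tau))Z(\tau)}{p(\tau)^3}\,d\tau\le8nZ(t)\int_{t_3}^\infty\frac\sigma{p^3}\,d\tau\le\frac{Z(t)}2 .
\]
So $Z\le2Z(t_3)$, and \eqref{om} proves the lemma.
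\end{proof}

\begin{lemma}\label{energy}
Conditions \eqref{cond} hold.
\end{lemma}

\begin{proof}
{\it Step 1: the first condition.} Let $\Omega_\vep=\{\Gamma(u)<3\vep\}$. For small $\vep$ we have $|x|\ge1/2$ and $0\le\psi\le3C_0\vep$ in $\Omega_\vep$. Now $1-v_r=-\psi_r\ge0$. Integrating along each ray, from its first point in $\overline{\Omega}_\vep$ up to $\partial B$, we get $\int_{\Omega_\vep}(1-v_r)=O(\vep)$. By \eqref{id} we also have $\int_{\Omega_\vep}\delta=O(\vep)$.

\smallskip
\noindent{\it Step 2: a Pohozaev identity.} Write $p$ for $p(u)$, and let
\[
S=\tfrac12\big(|\nabla u|^2+p^2\big)I-\nabla u\otimes\nabla u .
\]
By \eqref{prof}, $\operatorname{div}S=(pp'-g)\nabla u=-np^2\nabla v/v$. We multiply this by $\eta\phi\hat x$, where
\[
\phi=3C_0\vep-\psi,\qquad\eta=\chi(\Gamma(u)/\vep),
\]
and $\chi\in C^1_c((\frac12,3))$ is nonnegative and equal to $1$ on $[1,2]$. Integration by parts gives
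\[
\int\Big(\eta\,S\hat x\cdot\nabla\phi+\phi\,S\hat x\cdot\nabla\eta+\frac{\eta\phi}{|x|}\big(\operatorname{tr}S-S\hat x\cdot\hat x\big)\Big)=\int\eta\phi\,\frac{np^2v_r}v .
\]
Using $|\nabla\psi|^2=1+|\nabla v|^2-2v_r$, one computes
\begin{gather*}
S\hat x\cdot\nabla\phi=\tfrac12p^2(1+v_r)|\nabla\psi|^2,\qquad S\hat x\cdot\nabla\eta=-\frac{\chi'}{2\vep}\,\delta\,v_r,\\
\operatorname{tr}S-S\hat x\cdot\hat x=p^2\Big(nv_r+\frac n2|\nabla\psi|^2-|\nabla_\tau v|^2\Big).
\end{gather*}
With $Q=(1+v_r)|\nabla\psi|^2$, which is nonnegative because $|\nabla v|\le1$, the identity becomes
\begin{equation}\label{poh}
\frac12\int\eta p^2Q+\int\frac{\eta\phi p^2}{|x|}\Big(\frac n2|\nabla\psi|^2+nv_r\frac\psi v-|\nabla_\tau v|^2\Big)=\frac1{2\vep}\int\chi'\phi\,\delta\,v_r .
\end{equation}

\noindent{\it Step 3: the second condition.} In $\Omega_\vep$ we have $0\le\phi\le3C_0\vep$, so the right-hand side of \eqref{poh} is $O(\vep)$ by Step 1. For small $\vep$ we also have $\psi/v\le1/2$ there, and then
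\[
\frac n2|\nabla\psi|^2+nv_r\frac\psi v\ge0,\qquad|\nabla_\tau v|^2\le Q .
\]
Both inequalities are clear if $v_r\ge0$. If $v_r<0$, they follow from $|\nabla\psi|^2\ge1-v_r\ge1$ and $|\nabla_\tau v|^2\le1-v_r^2$. Hence $(\frac12-6C_0\vep)\int\eta p^2Q=O(\vep)$. Since $\delta^2\le(1-v_r^2)^2\le2Q$ and $p(\infty)=\infty$, we conclude that
\[
\int_{A_\vep}\delta^2\le\frac{C\vep}{\inf_{A_\vep}p(u)^2}=o(\vep).\qedhere
\]
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.} Lemmas \ref{grad} and \ref{energy} provide the assumptions of Theorem~\ref{crit}.\qed

\medskip
It remains to relate the damped condition to existence.

\begin{lemma}\label{nec}
If \eqref{large} has a solution in $B$, then $g$ satisfies \KO{n}.
\end{lemma}

\begin{proof}
Let $t_0=\min u$ and $b(t)=\max\{|x|:u(x)\le t\}$ for $t\ge t_0$. The maximum is attained only where $u=t$, and $b$ is strictly increasing. Suppose that $\tilde p$ is positive and $C^1$ on $[t_0,\tilde T)$, with $\tilde T>t_0+1$, and that
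\begin{equation}\label{sub}
\tilde p\tilde p'+n\tilde p\ge g,\qquad\int_{t_0}^{t_0+1}\frac{dt}{\tilde p}<b(t_0+1)-b(t_0).
\end{equation}
Let $\tilde\rho'=1/\tilde p$. We claim that $b-\tilde\rho$ is nondecreasing on $[t_0+1,\tilde T)$. For $t$ in this interval, let $x$ maximize $|x|-\tilde\rho(u)$ over $\{u\le t\}$. The maximum value is $\max_{[t_0,t]}(b-\tilde\rho)$, so $u(x)>t_0$ by \eqref{sub}. If $u(x)<t$, then $x\ne0$ and $|\nabla\tilde\rho(u)|=1$ at $x$, and \eqref{eqv} gives $n/|x|\le\Delta\tilde\rho(u)\le n$, which is false. So $u(x)=t$, and the claim follows.

Let $p$ solve $pp'+np=g$ with $p(t_0)=A$, and let $[t_0,T)$ be the maximal interval on which it is positive. For large $A$ we have $T>t_0+1$, and $p$ satisfies \eqref{sub}. By the claim, $\rho(t)=\int_{t_0}^td\tau/p$ is bounded. It is therefore enough to show that $T=\infty$.

Suppose that $T<\infty$. Then $F=p^2e^{2n\rho}$ tends to $0$ at $T$, and it is Lipschitz since $F'=2ge^{2n\rho}$. For small $\lambda>0$ let $\tilde T$ be the first point where $F=\lambda$, and put $\tilde p=(p^2-\lambda e^{-2n\rho})^{1/2}$ on $[t_0,\tilde T)$. Then
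\[
\tilde p\tilde p'=g-n\tilde p^2/p\ge g-n\tilde p,
\]
and \eqref{sub} holds if $\lambda$ is small. By the claim, $b(\tilde T)-b(t)\ge\int_t^{\tilde T}d\tau/\tilde p$ for $t_0+1\le t<\tilde T$. As $\tilde p\to0$ at $\tilde T$, the function $b$ has an infinite left derivative at $\tilde T$. This holds for every small $\lambda$, contradicting (N).
\end{proof}

\noindent{\bf Proof of Theorem \ref{T2}.} Nonexistence follows from Lemma~\ref{nec}, and local symmetry from Theorem~\ref{main}. Assume now that $g(u)\ge0$. Fix $x_0$ with $\nabla u(x_0)\ne0$. For $t>u(x_0)$, consider the annulus containing $x_0$, in which $u=U(|x-z|)$. Its boundary points belong to none of the annuli, so at each of them either $u=t$ or $\nabla u=0$.

Since $r^nU'$ is positive and nondecreasing, $u=t$ on the outer sphere. On the inner sphere $u<t$, so $\nabla u=0$. The subharmonic function $u$ is then harmonic, and hence constant, in the inner ball. Thus the component of $\{u<t\}$ containing $x_0$ is a ball in which $u$ is radial about the center. These balls increase to $B$ as $t\to\infty$, so $u$ is radial.\qed

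\medskip
\noindent{\bf Proof of Theorem \ref{T1}.} Part (i) is contained in Theorem~\ref{T2}.

(ii) The solution $u$ is locally symmetric. Take one of the annuli, with center $z$, and a rotation $\mathcal O$ about $z$. In the convex set $B\cap\mathcal O^{-1}B$, the difference $h=u-u\circ\mathcal O$ solves $\Delta h=q(x)h$ with $q$ locally bounded, and it vanishes in the annulus. By unique continuation $h\equiv0$. Since $u$ is finite in $B$ and blows up on $\partial B$, this forces $\mathcal O^{-1}B=B$. As $\mathcal O$ is arbitrary, $z=0$ and $u=U(|x|)$. This applies to every annulus, so $U'\ge0$. If $U'(r_0)=0$ for some $r_0>0$, then $U''(r_0)=0$ and $g(U(r_0))=0$. By uniqueness for the Cauchy problem $U$ would be constant, which is absurd.

(iii) We build a supersolution; compare \cite{DDGR} for the case $g\ge0$. Let $g(t_0)\le0$ and $n<c'<c_*$. By Lemma~\ref{ode} there is a solution of $pp'+c'p=g$ on $[t_0,\infty)$ with $p\to\infty$ and $1/p$ integrable. For large $\lambda$ let $t(\lambda)$ be the last point where $p^2=\lambda$. There $p'\ge0$, so $g(t(\lambda))>0$. Put $\tilde p=\sqrt{p^2-\lambda}$ and $\ell(\lambda)=\int_{t(\lambda)}^\infty dt/\tilde p$. By Fubini's theorem, treating separately $p^2\le4M$ and $p^2>4M$,
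\[
\frac1M\int_M^{2M}\ell(\lambda)\,d\lambda\le4\int_{t(M)}^\infty\frac{dt}p\longrightarrow0\quad\text{as }M\to\infty .
\]
Fix $\lambda$ with $\ell=\ell(\lambda)<1-n/c'$. Let $\bar u=t(\lambda)$ for $|x|\le1-\ell$, and define $\bar u$ by $\int_{\bar u}^\infty dt/\tilde p=1-|x|$ elsewhere. As $\tilde p\tilde p'+c'\tilde p\le g$, this is a $C^1$ supersolution which blows up on $\partial B$.

The constant $t_0$ is a subsolution, and the constants $t(j)$, for large integers $j$, are supersolutions. Monotone iteration gives a minimal solution $u_j\ge t_0$ with boundary value $t(j)$. These solutions increase with $j$ and stay below $\bar u$. Their limit solves \eqref{large}.\qed

\begin{remark}\label{example}
Let $p(t)=1+t^4\sin^2t$ and $g=pp'+p$. Then $1/p$ is integrable, so $c_*\ge1$. If we had $c_*>1$, Lemma~\ref{ode} would give a solution $\bar p>p$ of $\bar p\bar p'+\bar p=g$ tending to infinity. This is impossible, since $\bar p^2-p^2$ decreases and $p(j\pi)=1$. So $R_*=N-1$. As $g$ changes sign, large solutions exist and are all radial when $R>N-1$, and there are none when $R<N-1$.
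\end{remark}

We end with a condition under which there is no exceptional radius. It holds in particular whenever $g(t)/t$ is bounded below as $t\to\infty$.

\begin{corollary}\label{cor}
Let $g$ be locally Lipschitz. Assume that, for some constants $K,L\ge0$, the function $\tilde G(t)=G(t)+Kt^2$ satisfies $0<\tilde G(\tau)\le L\tilde G(t)$ for all large $\tau\le t$. Then $R_*\in\{0,\infty\}$. Consequently, for every $R>0$, all solutions of \eqref{large} are radial and radially increasing.
\end{corollary}

\begin{proof}
Suppose that \eqref{KO} holds for some $c>0$. Then $p^2\le2G+C\le C'\tilde G$ near infinity, so $\tilde G^{-1/2}$ is integrable there. It follows that
\[
t\,\tilde G(t)^{-1/2}\le2\sqrt L\int_{t/2}^t\tilde G^{-1/2}\longrightarrow0 .
\]
Hence $G/\tilde G\to1$ and, for a large fixed $t_0$, $\int_{t_0}^t\sqrt{2G}\le Ct\sqrt{G(t)}=o(G(t))$. Given any $c'>0$, define $\tilde p$ for large $t$ by $\tilde p^2=2G-2c'\int_{t_0}^t\sqrt{2G}$. Then $G\le\tilde p^2\le2G$ near infinity, and $\tilde p\tilde p'=g-c'\sqrt{2G}\le g-c'\tilde p$. So \KO{c'} holds, and $c_*=\infty$. The last assertion follows from Theorem~\ref{T1}.
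\end{proof}

\end{document}
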